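\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{result}{Result}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}

\title{Tight Round Bounds for Directed Densest Subgraph\\ in Sublinear MPC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the directed densest subgraph problem in Massively Parallel Computation (MPC) with $O(n^\delta)$ memory per machine. We compute a $(1+\eps)$-approximation in $O(\log\log n)$ rounds with $O(m)+\tO(n)$ total memory. This improves the $(2+\eps)$-approximation of Mitrovi\'c, Pan, Qaempanah and Raeisi, which takes $\tO(\sqrt{\log n})$ rounds and $O(m+n^{1+\delta})$ total memory. More generally, for every $\alpha\ge 1+\eps$ we compute an $\alpha$-approximation in $O(\log(1+\log_\alpha n))$ rounds with near-linear total memory. Assuming the one-versus-two cycles conjecture, we prove that this number of rounds is optimal for every such $\alpha$, even when the total memory is an arbitrary polynomial.
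\end{abstract}

\section{Introduction}
The directed densest subgraph (DS) problem asks for vertex sets $S,T$ of a directed graph that maximize $|E(S,T)|/\sqrt{|S||T|}$. It is a basic primitive of graph mining and can be solved in polynomial time~\cite{Cha00}. We consider it in the sublinear memory regime of MPC, where no machine can hold even the vertex set.

In this regime, \cite{BGM14} gave a $(1+\eps)$-approximation in $O(\log n)$ rounds, and \cite{GLM19} reduced the rounds to $\tO(\sqrt{\log n})$ for undirected graphs. Mitrovi\'c, Pan, Qaempanah and Raeisi~\cite{MPQR25} reached $\tO(\sqrt{\log n})$ rounds for directed graphs with ratio $2+\eps$. They asked whether the ratio can be lowered and whether the $\sqrt{\log n}$ bound can be broken.

Building on the orientation algorithm of \cite{GG25}, Mitrovi\'c, Pan and Sheu~\cite{MPS26} broke this bound for undirected graphs at the price of a ratio of $4+\eps$ or more. They left open a constant ratio in $\mathrm{poly}(\log\log n)$ rounds, and noted that near-linear total memory is hard to obtain for DS. With near-linear memory \emph{per machine}, $O(1)$ rounds suffice~\cite{MP26}. This leads to the question: \emph{how many sublinear MPC rounds does a given approximation of directed DS require?}

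\subsection{Our contributions}
Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Approximation & Rounds & Total memory & Reference\\ \hline
Undirected & $1+\eps$ & $\tO(\sqrt{\log n})$ & $\tO(m+n^{1+\delta})$ & \cite{GLM19}\\
 & $4+\eps$ & $\tO(\log^{1/3}n)$ & $\tO(m+n^{1+\delta})$ & \cite{MPS26}\\
 & $6+\eps$ & $\tO(\log^{1/4}n)$ & $\tO(m+n^{1+\delta})$ & \cite{MPS26}\\ \hline
Directed & $1+\eps$ & $O(\log n)$ & $\tO(m+n)$ & \cite{BGM14}\\
 & $2+\eps$ & $\tO(\sqrt{\log n})$ & $O(m+n^{1+\delta})$ & \cite{MPQR25}\\
 & $1+\eps$ & $O(\log\log n)$ & $O(m)+\tO(n)$ & This work\\
 & $\alpha$ & $O(\log(1+\log_\alpha n))$ & $\tO(m+n)$ & This work\\
 & $\alpha$ & $\Omega(\log(1+\log_\alpha n))$ & polynomial & This work (conditional)\\ \hline
\end{tabular}
\caption{DS with $O(n^\delta)$ memory per machine, for constants $\eps>0$ and $\delta\in(0,1)$.}
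\label{tab}
\end{table}

\begin{result}[Theorem~\ref{thm:upper} rephrased]
A $(1+\eps)$-approximate directed DS can be found in $O(\log\log n)$ sublinear MPC rounds with $O(m)+\tO(n)$ total memory. For any $\alpha\in[1+\eps,n]$, an $\alpha$-approximation takes $O(\log(1+\log_\alpha n))$ rounds with $\tO(m+n)$ total memory.
\end{result}

This improves the ratio, the rounds and the total memory of \cite{MPQR25} simultaneously, and answers both of their MPC questions.

\begin{result}[Theorem~\ref{thm:lower} rephrased]
Under the one-versus-two cycles conjecture, these round bounds are optimal for every $\alpha\in[1+\eps,n]$.
\end{result}

In particular, under the conjecture every ratio between $1+\eps$ and $2^{\log^{0.99}n}$ has round complexity $\Theta(\log\log n)$. The lower bound applies to arbitrary algorithms: it does not need the component stability assumption of \cite{GKU19,CDP21}. Both results also hold for undirected graphs.

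\section{Preliminaries}
\textbf{Directed densest subgraph.} The input has $n$ vertices and $m\ge1$ edges. We view it as a bipartite graph in which a directed edge from $u$ to $v$ joins the left copy of $u$ to the right copy of $v$. For a nonempty left set $S$ and a nonempty right set $T$, let $\rho(S,T)=|E(S,T)|/\sqrt{|S||T|}$, and let $\rho^*$ be the maximum. A pair is an \emph{$\alpha$-approximation} if $\rho(S,T)\ge\rho^*/\alpha$.

\textbf{Graphs with costs.} Our algorithm works on a loopless undirected multigraph $H=(V,E)$ with costs $k(v)\ge1$. We write $k(U)=\sum_{v\in U}k(v)$, $E(U)$ for the edges inside $U$, and $\deg_U(v)$ for the number of edges from $v$ to $U$. A nonempty set $U$ is \emph{$\beta$-dense} if $|E(U)|\ge\beta k(U)$. Each edge $uv$ gives two \emph{arcs}, $(u,v)$ and $(v,u)$. We assume $|E|\le N$ and $k(V)\le N$ for a parameter $N\in[n,n^3]$.

\textbf{Massively Parallel Computation.} Each machine stores $O(n^\delta)$ words. In a round, it computes locally and then sends and receives $O(n^\delta)$ words. Sorting, prefix sums, aggregation by key, and batches of lookups by key take $O(1)$ rounds, with total memory linear in the data and the requests~\cite{GSZ11,ASS18}. Our lower bound assumes the following conjecture, in its usual form with polynomially many machines; see \cite{GKU19,NS22}.

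\begin{conjecture}[One versus two cycles]\label{conj}
For every constant $\delta\in(0,1)$, an MPC algorithm with $O(n^\delta)$ memory per machine and polynomially many machines needs $\Omega(\log n)$ rounds to distinguish an $n$-cycle from two $(n/2)$-cycles with probability $2/3$.
\end{conjecture}

\textbf{Notation.} We assume that $n$ is large. In memory bounds, $\tO$ hides powers of $\log n$. ``With high probability'' means with probability $1-n^{-a}$ for any desired constant $a$. Sections~\ref{sec:base} and~\ref{sec:mpc} use a constant $\gamma\le1/100$ with $1/\gamma$ an integer, and a parameter $\lambda\in[\gamma,\ln n]$. Hidden constants depend on $\gamma$ and $\delta$, but not on $\lambda$. We set
\[
C=\frac8\gamma,\quad \eta=\frac\lambda C,\quad \sigma=1-20\gamma,\quad \beta=\frac{\sigma e^{-\lambda}}{1+\gamma},\quad \theta_1=\frac C4,\quad \theta_d=\frac C\gamma(2e^{\lambda})^d\ \ (d\ge2).
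\]

\section{The base algorithm}\label{sec:base}
Given that $H$ contains a $1$-dense set, our goal is to find a $\beta$-dense one. Every vertex has a \emph{level}, and in each step every edge pushes its lower endpoint $v$ up by about $1/k(v)$. The levels in a $1$-dense set then rise at average speed about $1$ or more. If no level set is $\beta$-dense, such a speed cannot be sustained.

To simulate many steps at once, a level must depend on few recent values. We therefore give each arc a \emph{delay} $d\in\{1,2,4,\dots\}$. Along this arc, the tail sees only the level that the head had $d$ steps ago. Later we ensure that few arcs have small delays.

Algorithm~\ref{alg:base} describes one \emph{run}. Let $x_t(v)$ be the level of $v$ after step $t$, with $x_t=x_0$ for $t<0$. An arc $(v,u)$ is \emph{active} in step $t$ if $x_{t-1}(u)>x_{t-1}(v)$, with ties broken by identifiers. Thus exactly one arc of each edge is active. The run has a \emph{hit} if some level set $\{v:x_t(v)\ge h\}$ is $\beta$-dense.

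\begin{algorithm}[h]
\caption{One run with fixed delays}\label{alg:base}
\textbf{Input:} graph with costs, delays, start levels $x_0$, length $L$
\begin{algorithmic}[1]
\For{$t=1,\dots,L$, and all vertices $v$ in parallel}
\State $A_1\gets$ the active arcs $(v,u)$ of delay $1$
\State $A_d\gets$ the arcs $(v,u)$ of delay $d$ with $x_{t-d}(u)+Cd\ge x_{t-1}(v)$, for $d\ge2$
\State Make each arc leaving $v$ a \emph{probe} of step $t$, independently with probability $1/k(v)$
\State $P_d\gets$ the number of probes in $A_d$
\If{$P_d\ge\theta_d$ for some $d\ge2$} $g_t(v)\gets C$
\Else\ $g_t(v)\gets\min\{C,P_1\}$
\EndIf
\State $x_t(v)\gets x_{t-1}(v)+g_t(v)$
\If{$|A_d|<2\theta_dk(v)$ for all $d\ge1$} \emph{mark} the arcs in $\bigcup_{d\ge2}A_d$\label{line:mark}
\EndIf
\EndFor
\State \Return $x_L$, and \emph{request} every arc that was marked in more than $\gamma L$ steps
\end{algorithmic}
\end{algorithm}

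Levels never fall, and they rise by at most $C$ per step. Hence every active arc of delay $d$ belongs to $A_d$. Also, each step marks fewer than $2\theta_dk(v)$ arcs of delay $d$ at $v$, so
\begin{equation}\label{eq:req}
\text{at most }2\theta_dk(v)/\gamma\text{ requested arcs of delay $d$ leave $v$.}
\end{equation}

\subsection{Comparison to prior work}
Without delays, this is a multiplicative weights method in the spirit of \cite{BGM14,SV20}. Sampling afresh in every step follows \cite{GU19,GLM19}. Earlier sublinear algorithms either freeze high-degree vertices for $\Theta(\sqrt{\log n})$ iterations~\cite{GLM19,MPQR25} or prune local views and pay for it in the ratio~\cite{GG25,MPS26}. Here, an arc that a run often fails to count is requested, and its delay is halved for later runs. After $O(\log\log n)$ halvings it is counted exactly. So the error caused by delays can be amortized over $O(\log\log n)$ runs.

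\subsection{Analysis of Algorithm~\ref{alg:base}}
Let $W(x)=\sum_vk(v)e^{\eta x(v)}$. The two lemmas below hold for all delays and all start levels.

\begin{lemma}[Slow growth without a hit]\label{lem:growth}
If $I$ is the indicator that the run has no hit, then $\E[I\cdot W(x_L)]\le e^{\eta\sigma L}W(x_0)$.
\end{lemma}
\begin{proof}
Condition on the steps before $t$, and suppose that no level set of $x_{t-1}$ is $\beta$-dense. Put $w_v=e^{\eta x_{t-1}(v)}$. Then
\[
F:=\sum_{uv\in E}\min\{w_u,w_v\}=\int_0^\infty|E(\{v:w_v>z\})|\,dz\le\beta W(x_{t-1}).
\]
An arc $(v,u)\in A_1(v)$ is active, so $\sum_vw_v|A_1(v)|\le F$. An arc $(v,u)\in A_d(v)$ with $d\ge2$ has $x_{t-1}(u)\ge x_{t-1}(v)-Cd$, so $w_v\le e^{\lambda d}\min\{w_u,w_v\}$. Hence $\sum_vw_v|A_d(v)|\le2e^{\lambda d}F$.

We have $g_t(v)\le P_1+\sum_{d\ge2}CP_d/\theta_d$ and $\E P_d=|A_d(v)|/k(v)$. Therefore
\[
\sum_vk(v)w_v\,\E g_t(v)\le F\Big(1+2\gamma\sum_{d\ge2}2^{-d}\Big)\le(1+\gamma)\beta W(x_{t-1}).
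\]
Since $e^{\eta g}\le1+\eta e^\lambda g$ for $0\le g\le C$, we obtain $\E W(x_t)\le(1+\eta\sigma)W(x_{t-1})$. Induction on $t$ finishes the proof.
\end{proof}

\begin{lemma}[Progress]\label{lem:progress}
Fix a set $U$ and a vertex $v$, and put $\nu(v)=(1+\gamma)k(v)+\gamma\deg_U(v)$. Let $\bar g(v)$ be the average of $g_t(v)$ over the steps. Let $\bar a(v)$ be the average number of active arcs from $v$ into $U$, and let $q(v)$ be the number of requested arcs from $v$ into $U$. Then
\[
\E\bar a(v)\le\nu(v)\,\E\bar g(v)+\gamma\deg_U(v)+\E q(v).
\]
\end{lemma}
\begin{proof}
Condition on the steps before $t$. This fixes the sets $A_d$ and the number $a_t$ of active arcs from $v$ into $U$. Each $P_d$ is binomial, so its variance is at most its mean.

\textbf{Case} $|A_d|\ge2\theta_dk(v)$ for some $d\ge1$. Then $\E P_d\ge2\theta_d\ge8$, and Chebyshev's inequality gives $P_d\ge\theta_d$ with probability at least $1/2$. In that event $g_t(v)\ge C/4$. Thus $\E g_t(v)\ge1/\gamma$ and $a_t\le\gamma\deg_U(v)\,\E g_t(v)$.

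\textbf{Case} $|A_d|<2\theta_dk(v)$ for all $d\ge1$. Then $\mu=\E P_1<C/2$. Using $z-C/2\le z^2/(2C)$ with $z=P_1-\mu$,
\[
g_t(v)\ge\min\{C,P_1\}\ge P_1-\frac{(P_1-\mu)^2}{2C}.
\]
So $\E g_t(v)\ge\mu/(1+\gamma)$, that is, $|A_1|\le(1+\gamma)k(v)\,\E g_t(v)$. Every active arc outside $A_1$ is marked on line~\ref{line:mark}.

In both cases, $a_t$ is at most $\nu(v)\,\E g_t(v)$ plus the number of marked arcs from $v$ into $U$. Now average over $t$. An arc that is not requested is marked in at most a $\gamma$ fraction of the steps.
\end{proof}

\section{$O(\log\log n)$ MPC rounds in the sublinear memory regime}\label{sec:mpc}

\subsection{Our improved approach}
Algorithm~\ref{alg:mpc} works in \emph{stages}, each of which will take $O(1)$ rounds. A vertex carries a \emph{height} $y(v)$ from one stage to the next and performs a run of length proportional to this height. Such a run needs $e^{O(\lambda y(v))}$ memory. We can afford this because, until there is a hit, the number of vertices above a given height decays exponentially. Meanwhile the heights in a $1$-dense set grow geometrically, which forces a hit.

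The simulation uses graph exponentiation~\cite{LW10}. Giving larger memory budgets to fewer vertices comes from the connectivity algorithms of \cite{ASS18,BDE19}. Preparing neighborhoods for later stages during earlier ones resembles the pipelining of \cite{GGJ20}.

\textbf{Parameters.} Let $K=128\gamma^{-4}e^{2\lambda}$. We choose three constants in order.
\begin{itemize}
\item $\kappa\ge1$ satisfies $(16K)^8\le e^{\delta\eta\kappa/12}$ for all $\lambda\ge\gamma$. It exists because $\ln(16K)=O(\eta)$.
\item $c=\min\{\gamma/(4C^2),\,1/(8\kappa)\}$.
\item $h_0\ge2/(c\gamma)$ is an integer with $\sum_{j\ge0}\exp(-\gamma^2ch_0e^{\gamma(j-1)}/C)\le1$.
\end{itemize}
Let $d_0\ge1$ be the least power of two with $e^{\lambda d_0}\ge N$, and let
\[
h_{\max}=h_0+\frac{\ln(N\log n)}{\eta},\qquad R=\Big\lceil\frac{\log_2d_0+2\ln h_{\max}}{c\gamma}\Big\rceil=O\Big(\log\Big(1+\frac{\ln n}{\lambda}\Big)\Big).
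\]

\begin{algorithm}[h]
\caption{Searches for a $\beta$-dense set}\label{alg:mpc}
\begin{algorithmic}[1]
\State Set all heights $y(v)$ to $h_0$ and all delays to $d_0$
\For{stages $s=1,\dots,R$}
\State Pick $\xi$ uniformly from $\{0,1/n,\dots,(n-1)/n\}$
\State For $j\ge0$, let $Y_j=h_0e^{\gamma(j-\xi)}$, $V_j=\{v:y(v)\ge Y_j\}$ and $L_j=\lceil cY_j\rceil$
\For{each nonempty \emph{band} $V_j\setminus V_{j+1}$, in parallel}
\State Run Algorithm~\ref{alg:base} on $H[V_j]$ from $x_0=y$ for $L_j$ steps; call the result $x^{j}$
\EndFor
\For{each $j$ and each $v$ in band $j$}
\State $y(v)\gets\max\{h_0,\ x^{j}(v)-(\sigma+\gamma)L_j\}$
\State Halve the delays of the arcs leaving $v$ that run $j$ requested
\EndFor
\If{$s$ is a multiple of $1/\gamma$} double all delays
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

The runs of one stage share their probes, and different stages use independent probes. Heights are multiples of $\gamma$. For $v$ in band $j$, with new height $y'(v)$, the choice of $h_0$ gives
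\begin{equation}\label{eq:len}
(1-\gamma)c\,y(v)\le L_j\le(1+\gamma)cY_j\le(1+\gamma)c\,y(v),\qquad y'(v)\le(1+2cC)\,y(v).
\end{equation}
For the analysis, we let Algorithm~\ref{alg:mpc} perform all $R$ stages. The implementation will stop at the first hit.

\subsection{Analysis of Algorithm~\ref{alg:mpc}}
The periodic doubling keeps small delays rare.

\begin{lemma}\label{lem:delays}
At all times, at most $K^dk(v)$ arcs of delay at most $d$ leave $v$, for each power of two $d$.
\end{lemma}
\begin{proof}
For $d\ge d_0$ this holds because $K^d\ge N$. For $d<d_0$, let $f_d$ be the number of such arcs. Initially $f_d=0$. A doubling replaces $f_d$ by $f_{d/2}$, or by $0$ if $d=1$. At most $1/\gamma$ stages pass until the next doubling, and by \eqref{eq:req} each adds at most $2\theta_{2d}k(v)/\gamma$ to $f_d$. Induction on $d$ gives
\[
f_d\le\frac{2k(v)}{\gamma^2}(\theta_2+\theta_4+\dots+\theta_{2d})\le\frac{4\theta_{2d}k(v)}{\gamma^2}\le K^dk(v).\qedhere
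\]
\end{proof}

Call the heights \emph{thin} if, for every $h$, at most $N\log n\cdot e^{-\eta(h-h_0)}$ vertices have height at least $h$. Thin heights are at most $h_{\max}$.

\begin{lemma}\label{lem:thin}
With probability $1-o(1)$, the following holds for every $s\le R$: if stages $1,\dots,s$ have no hit, then the heights after stage $s$ are thin.
\end{lemma}
\begin{proof}
Let $W_s=W(y)$ after stage $s$, and let $I_s$ indicate that there has been no hit so far. The vertices whose new height is $h_0$ contribute at most $W_0=k(V)e^{\eta h_0}$ to $W_s$. Condition on the earlier stages and on $\xi$, and apply Lemma~\ref{lem:growth} to each run:
\[
\E[I_sW_s]\le W_0+I_{s-1}W_{s-1}\sum_je^{-\eta\gamma L_j}\le W_0+I_{s-1}W_{s-1}.
\]
The last step uses $\eta\ge\gamma/C$ and the choice of $h_0$. Hence, unconditionally, $\E[I_sW_s]\le(s+1)W_0$. By Markov's inequality, $I_sW_s\le W_0\log n$ for all $s$, except with probability $(R+1)^2/\log n=o(1)$. Since $k(v)\ge1$ and $k(V)\le N$, the bound $W_s\le W_0\log n$ implies thinness.
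\end{proof}

\begin{lemma}\label{lem:rise}
If $H$ has a $1$-dense set $U$, then with probability at least $\gamma/C$ the heights after stage $R$ are not thin.
\end{lemma}
\begin{proof}
Let $m_U=|E(U)|$, and define $\nu$ as in Lemma~\ref{lem:progress}. Then $\sum_{v\in U}\nu(v)\le(1+3\gamma)m_U$. We track
\[
\Phi=\frac1{m_U}\sum_{v\in U}\nu(v)\ln y(v).
\]
Fix a stage and condition on the earlier ones. For each $v\in U$, let $\bar g(v)$, $\bar a(v)$ and $q(v)$ refer to the run of $v$'s own band. Let $J=\sum_{v\in U}q(v)$ be the number of arcs inside $U$ that are halved in this stage.

\emph{Most edges of $U$ are counted.} Take an edge $uv$ inside $U$ with $y(v)\le y(u)$ and $v$ in band $j$. If $u$ is also in band $j$, one arc of the edge is active in every step of run $j$. If $y(u)>y(v)+CL_j$, then $(v,u)$ is active throughout run $j$. In either case the edge contributes at least $1$ to $\sum_{v\in U}\bar a(v)$.

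Otherwise, a band boundary lies in the interval $(y(v),(1+2cC)y(v)]$. Over the choice of $\xi$, this has probability at most $2cC/\gamma+1/n\le\gamma$. So $\E\sum_{v\in U}\bar a(v)\ge(1-\gamma)m_U$. Passing to $H[V_j]$ only lowers degrees, so Lemma~\ref{lem:progress} gives
\begin{equation}\label{eq:gain}
\sum_{v\in U}\nu(v)\,\E\bar g(v)\ge(1-3\gamma)m_U-\E J.
\end{equation}

\emph{The potential grows.} We have $y'(v)\ge(1+z)y(v)$ with $z=\frac{L_j}{y(v)}(\bar g(v)-1+19\gamma)$. By \eqref{eq:len}, $|z|\le2cC$ and $z\ge c((1-\gamma)\bar g(v)-1+18\gamma)$. Since $\ln(1+z)\ge z-z^2$ and $z^2\le c\gamma$,
\[
\ln y'(v)-\ln y(v)\ge c\big((1-\gamma)\bar g(v)-1+17\gamma\big).
\]
Together with \eqref{eq:gain}, the expected increase of $\Phi$ in this stage is at least
\[
c\Big((1-\gamma)(1-3\gamma)-\frac{\E J}{m_U}-(1-17\gamma)(1+3\gamma)\Big)\ge c\Big(10\gamma-\frac{\E J}{m_U}\Big).
\]
A delay starts at $d_0$, stays at least $1$, and is doubled at most $\gamma R$ times. It is therefore halved at most $\log_2d_0+\gamma R\le2\gamma R$ times. There are $2m_U$ arcs inside $U$, so the values of $J$ sum to at most $4\gamma Rm_U$. The expected total increase of $\Phi$ is thus at least $6c\gamma R$.

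By \eqref{eq:len}, the total increase never exceeds $3cCR$. If the final heights are thin, it is at most $2\ln h_{\max}\le c\gamma R$. So they are not thin with probability at least $5\gamma/(3C)$.
\end{proof}

\subsection{Simulating a stage in $O(1)$ rounds}
We draw the probes of all stages in advance, for the steps $t\le h_{\max}$. This is enough while the heights are thin. The \emph{time graph} of stage $s'$ has nodes $(v,t)$ with $0\le t\le h_{\max}$ and two kinds of \emph{links}:
\begin{itemize}
\item a link of length $1$ from $(v,t)$ to $(v,t-1)$;
\item for each probe $(v,u)$ of step $t$ of stage $s'$, a link from $(v,t)$ to $(u,t-1)$ whose length is the current delay of that arc.
\end{itemize}
Only the lengths change from stage to stage. Let $M_r=(16K)^r\log^2n$.

\begin{lemma}\label{lem:balls}
With high probability, the following holds at the start of every stage $s$, in the time graph of every stage $s'\ge s$, for every $r\le h_{\max}$. Each node has at most $M_r$ nodes within distance $r$, and at most $M_r$ outgoing links of length at most $r$.
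\end{lemma}
\begin{proof}
The current delays are independent of the probes of stage $s'$, so we condition on them. Explore from a fixed node. At time $i=1,2,\dots$, for each $d\le i$, reveal the links of length $d$ that leave nodes at distance $i-d$. No random choice is revealed twice, and every node at distance $i$ is the head of a link revealed at time $i$.

We claim that at most $B_i=(8K)^i\log^2n$ links are revealed at time $i$. Assume this for earlier times. At most $B_{i-1}\le B_i/8$ links of the first kind are revealed. By Lemma~\ref{lem:delays}, the number of the second kind is a sum of independent indicators with mean at most $\sum_{d=1}^iK^dB_{i-d}\le B_i/7$. It exceeds $B_i/2$ with probability $e^{-\Omega(\log^2n)}$, by a Chernoff bound. A union bound and $\sum_{i=0}^rB_i\le M_r$ finish the proof.
\end{proof}

\begin{lemma}\label{lem:sim}
There is an MPC algorithm with $O(R)$ rounds, $O(n^\delta)$ memory per machine and $\tO(N)$ total memory that returns either a $\beta$-dense set or nothing. If $H$ has a $1$-dense set, it returns a set with high probability.
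\end{lemma}
\begin{proof}
We simulate Algorithm~\ref{alg:mpc} and return the dense set of the first hit. We give up if the heights are not thin or a memory bound would be exceeded. Assume the event of Lemma~\ref{lem:balls}.

\emph{Stored balls.} For each power of two $r$ with $\kappa r\ge2h_0$, let $V^r=\{v:y(v)\ge\kappa r\}$. At the start of stage $s$, we store a ball $\mathcal B_r(v,t)$ for each such $r$, each $s'\ge s$, each $v\in V^r$ and each $t$. It consists of the nodes within distance $r$ of $(v,t)$ in the time graph of stage $s'$, restricted to the vertices of $V^r$. Before the first stage all $V^r$ are empty.

We allot $\tO(M_r^8)$ words to each ball. Thinness gives $|V^r|\le N\log n\cdot e^{-\eta\kappa r/2}$, and the choice of $\kappa$ gives $M_r^8=\tO(e^{\delta\eta\kappa r/12})$. So the total is $\tO(N)$. If $V^r\ne\emptyset$, then $e^{\eta\kappa r/2}\le N\log n$. Hence $M_r^8=\tO(n^{\delta/2})$, and the allotment fits on one machine.

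\emph{Performing the runs.} If $Y_j<4h_0$, then $L_j=O(1)$ and we perform run $j$ one step at a time. Otherwise, let $r$ be the largest power of two with $\kappa r\le Y_j$. Then $\kappa r\ge2h_0$, $V_j\subseteq V^r$, and $r\ge4cY_j\ge2L_j$.

We form a record for each node $(u,t)$ with $u\in V_j$, using only probes whose heads are in $V_j$. It contains $y(u)$ and the at most $M_r$ probes of delay at most $L_j$, with the heights of their heads. Probes of a delay $d>L_j$ read only start levels. For each such $d$, the record contains just the $\lceil\theta_d\rceil$-th largest height among their heads, or $-\infty$ if there are fewer. This number and $x_{t-1}(u)$ decide whether $P_d\ge\theta_d$.

So $x_t(u)$ is determined by this record, by $x_{t-1}(u)$, and by the values $x_{t-d}(u')$ for probes $(u,u')$ of delay $d<t$. The node $(u',t-d)$ is within distance $2d$ of $(u,t)$. By induction, $x_t(v)$ depends only on the records of nodes within distance $2t\le r$ of $(v,t)$. The machine holding $\mathcal B_r(v,t)$ fetches these records and computes $x_t(v)$.

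Once all levels are known, sorting and counting give the sets $A_d$, the requests, and the new heights and delays. To detect a hit, we sort the vertices by level for each $(j,t)$, assign each edge to its lower endpoint, and take prefix sums. All of this takes $O(1)$ rounds and $\tO(N)$ memory.

\emph{Updating the balls.} The smallest $r$ is a constant, and we recompute its balls by $r$ steps of search. For larger $r$, consider a path in the new $V^r$ of new length at most $r$. Delays are at most halved in a stage, so its old length is at most $2r$. Heights are at most doubled, so the path lies in the old $V^{r/2}$.

Cut off its longest prefix of old length at most $r/2$, then one more link, and repeat. Each prefix together with its following link has old length more than $r/2$. The path therefore consists of at most four pieces of old length at most $r/2$, joined by at most three links.

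Starting from $(v,t)$, we alternately fetch old balls $\mathcal B_{r/2}$ and links of new length at most $r$, discarding nodes outside the new $V^r$. After seven such fetches, we have $O(M_r^7)$ nodes that include the new ball. We fetch their links of new length at most $r$ and compute that ball locally. This takes $O(1)$ rounds and stays within the allotment.

\emph{Success probability.} Suppose $H$ has a $1$-dense set. With probability $\gamma/C-o(1)$, the events of Lemmas~\ref{lem:thin}, \ref{lem:rise} and~\ref{lem:balls} all hold. Then there is a hit, and the heights are thin at the start of every stage up to the first hit. So the simulation finds it. We run $O(\log n)$ independent copies in parallel.
\end{proof}

It remains to reduce directed DS to graphs with costs. The reduction follows \cite{Cha00,SW20} and uses the degree thresholds of \cite{MPQR25}. Sampling after a single peeling step is due to \cite{MP26}. We include the proofs.

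\begin{theorem}\label{thm:upper}
Fix $\eps>0$ and $\delta\in(0,1)$. For every $\alpha\in[1+\eps,n]$, there is an MPC algorithm that outputs an $\alpha$-approximate directed densest subgraph with high probability in $O(\log(1+\log_\alpha n))$ rounds. It uses $O(n^\delta)$ memory per machine and $\tO(m+n)$ total memory. If $\alpha$ is constant, the total memory is $O(m)+\tO(n)$.
\end{theorem}
\begin{proof}
Let $\lambda=\frac12\ln\alpha$. Choose $\gamma\le\frac12\ln(1+\eps)$ so small that $\frac{(1+\gamma)^2}{\sigma(1-2\gamma)}\le\sqrt{1+\eps}$.

\paragraph{Algorithm description.}
We try in parallel all pairs $(a,b)$ of powers of $1+\gamma$ in $[1/4,n]$. The graph $G_{a,b}$ keeps the left vertices of input degree at least $a$, with cost $a$, and the right vertices of input degree at least $b$, with cost $b$. We take four copies of each edge and multiply the costs by four, so that all costs are at least $1$. We then apply Lemma~\ref{lem:sim}. Among the returned sets, we output one with the largest $ab$.

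\paragraph{Algorithm approximation.}
Let $(S^*,T^*)$ be optimal, with $m^*$ edges. Put $k_S=m^*/(2|S^*|)$ and $k_T=m^*/(2|T^*|)$, so that $\rho^*=2\sqrt{k_Sk_T}$. Deleting a vertex of $S^*$ cannot raise the density, so it has at least $m^*(1-\sqrt{1-1/|S^*|})\ge k_S$ neighbors in $T^*$. In particular it has a neighbor, and so $k_S\ge1/2$. The same holds for $T^*$ and $k_T$.

Consider the \emph{correct} pair, with $a\le k_S<(1+\gamma)a$ and $b\le k_T<(1+\gamma)b$. The set $S^*\cup T^*$ survives in $G_{a,b}$ and is $1$-dense there. So this pair returns a set with high probability. For any pair, a $\beta$-dense set $S\cup T$ satisfies
\[
|E(S,T)|\ge\beta(a|S|+b|T|)\ge2\beta\sqrt{ab}\sqrt{|S||T|}.
\]
The output therefore has density at least $\beta\rho^*/(1+\gamma)$. By the choice of $\gamma$ and $\lambda$, we have $(1-2\gamma)\beta/(1+\gamma)\ge1/\alpha$. The spare factor $1-2\gamma$ is used below.

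\paragraph{Algorithm memory and round complexity.}
In $G_{a,b}$, a vertex's cost is at most its input degree. We may therefore take $N=8m+n$. There are $O(\log^2n)$ pairs, so the total memory is $\tO(m+n)$. The number of rounds is $O(R)=O(\log(1+\log_\alpha n))$.

Now let $\alpha$ be constant, and put $\mu=\min\{a,b\}$. For the correct pair, $(\rho^*)^2\le5ab$. If $A$ is the kept left set and $m_A$ is the number of input edges at $A$, then $a|A|\le m_A\le\rho^*\sqrt{|A|n}$. This gives $m_A\le(\rho^*)^2n/a\le5nb$. Combining this with $a|A|\le an$ and the symmetric bounds, $G_{a,b}$ has at most $5n\mu$ edges and total cost at most $10n\mu$. We discard all pairs that violate these two bounds.

If $\mu\le\log^2n$, we already have $N=\tO(n)$. Otherwise, instead of copying edges, we keep each edge with probability $p=\log^2n/\mu$ and multiply the costs by $(1-\gamma)p$. Again $N=\tO(n)$ with high probability, and every cost is at least $\frac12\log^2n$. By Chernoff bounds, a set $U$ that was not $(1-2\gamma)\beta$-dense becomes $\beta$-dense with probability $e^{-\Omega(|U|\log^2n)}$, and $S^*\cup T^*$ stays $1$-dense with high probability. A union bound over all $U$ shows that we lose only the spare factor.

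To build these graphs, we attach both endpoint degrees to each edge and send the edge to a random machine. The machines aggregate the counts for all pairs and then generate the edges for the pairs that were kept. Each input edge produces $\tO(1)$ words, and $\tO(n)$ words are produced in expectation. By a Chernoff bound, the loads are balanced with $O(m)+\tO(n)$ total memory.
\end{proof}

\emph{Remark.} For undirected DS, guess the optimal density $a$, keep the vertices of degree at least $a$, and give each of them cost $a$. The rest is unchanged.

\section{A matching conditional lower bound}

\subsection{Our approach}
A regular graph of large girth is dense, but locally it looks like a tree. We turn such a graph into a forest one edge at a time. A DS algorithm distinguishes the two ends of this sequence, so on average it distinguishes neighboring members slightly. We show that this suffices to multiply many permutations, which in turn speeds up the cycle problem.

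Hiding paths inside a simulated graph is the idea behind the lower bounds of \cite{GKU19,CDP21} for component-stable algorithms. We avoid that assumption by controlling the isomorphism type of the whole graph and relabeling it at random.

Fix integers $\Delta\ge3$, $\ell\ge2$ and $M\ge2$. By a theorem of Erd\H{o}s and Sachs~\cite{ES63}, for every $g\ge3$ there is a $\Delta$-regular graph of girth at least $g$ on at most $4\Delta^g$ vertices. Let $X$ be such a graph for $g=2\ell+2$, with edges $e_1,\dots,e_q$.

Let $Q$ be the complete $(\Delta-1)$-ary tree of depth $\ell$. To \emph{hang} $Q$ on a vertex is to join that vertex to the root of a new copy of $Q$. A \emph{double tree} consists of two copies of $Q$ with adjacent roots. Obtain $X_i$ from $X$ by deleting each of $e_1,\dots,e_i$ and hanging $Q$ on both of its endpoints. Let $Z_i$ be the disjoint union of $X_i$ and $M-1+q-i$ double trees. Then $Z_0$ contains $X$, and $Z_q$ is a forest of maximum degree $\Delta$.

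Let $0\le i<q$ and $e_{i+1}=uv$. All vertices of $X_i$ have degree $\Delta$, except for leaves at distance more than $\ell$ from $v$. By the girth bound, the vertices within distance $\ell$ of $v$ in $X_i-e_{i+1}$ induce a copy of $Q$ that avoids $u$. Call it $Q_v$ and identify it with $Q$.

Given permutations $\pi_1,\dots,\pi_\ell$ of $[M]$ and elements $a,b\in[M]$, we build a graph $F_i(a,b)$.
\begin{enumerate}
\item Start with the vertices $[M]\times V(Q)$. For each $x\in[M]$ and each node $z'$ of depth $j\ge1$ with parent $z$, join $(x,z)$ to $(\pi_j(x),z')$.
\item Add $X_i-V(Q_v)$, and join $u$ to $(a,\mathrm{root})$. For each edge of $X_i$ from a leaf $z$ of $Q_v$ to a vertex $w$ outside $Q_v$, join $(b,z)$ to $w$.
\item Hang $Q$ on $(x,\mathrm{root})$ for each $x\ne a$, and add $q-i$ double trees.
\end{enumerate}

\begin{lemma}\label{lem:hybrid}
Let $\pi=\pi_\ell\circ\dots\circ\pi_1$. Then $F_i(a,b)$ is isomorphic to $Z_i$ if $\pi(a)=b$, and to $Z_{i+1}$ otherwise.
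\end{lemma}
\begin{proof}
The first step creates $M$ disjoint copies of $Q$. The copy with root $(x,\mathrm{root})$ has its leaves in $\{\pi(x)\}\times V(Q)$.

If $\pi(a)=b$, copy $a$ takes the place of $Q_v$ and restores $X_i$. The other $M-1$ copies become double trees.

Otherwise, copy $a$ hangs on $u$. Copy $\pi^{-1}(b)$ takes the place of $Q_v$, and $Q$ hangs on its root. This forms $X_{i+1}$, and the other $M-2$ copies become double trees.
\end{proof}

\begin{theorem}\label{thm:lower}
Assume Conjecture~\ref{conj}. Fix $\eps>0$, $\delta\in(0,1)$ and a function $\alpha=\alpha(n)\in[1+\eps,n]$. No MPC algorithm with $O(n^\delta)$ memory per machine and polynomially many machines outputs an $\alpha$-approximate directed densest subgraph with probability $2/3$ in $o(\log(1+\log_\alpha n))$ rounds.
\end{theorem}
\begin{proof}
Suppose $\mathcal A$ is such an algorithm. We use it to solve the cycle problem on $n$ vertices.

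\paragraph{Parameters.}
Let $\zeta=\min\{\delta,1-\delta\}/2$, $N=\lceil n^{1+\zeta}\rceil$ and $M=2n$. Put $\alpha=\alpha(N)$ and $\Delta=\lfloor4\alpha^2\rfloor+1$. Let $\ell$ be the largest integer with $\Delta^{7\ell}\le n^\zeta$.

Let $r\ge1$ be the number of rounds of $\mathcal A$ on $N$ vertices. By assumption $r=o(\log(1+\log_\alpha N))$. Hence $\log_\alpha N\to\infty$, $\ell=\Theta(\log_\alpha N)$ and $r=o(\log\ell)$.

Each $X_i$ has size $O(\Delta^{6\ell})$, so every machine can construct it locally. Each $Z_i$ has $O(n\Delta^\ell+\Delta^{6\ell})$ vertices, which is at most $N$, and we pad it with isolated vertices to exactly $N$. On these graphs, $\mathcal A$ uses $O(n^{\delta'})$ memory per machine, where $\delta'=(1+\zeta)\delta<1$.

\paragraph{A test.}
Given an undirected graph on $N$ vertices, relabel its vertices uniformly at random and replace each edge by two opposite directed edges. Sort the edges, distribute them to the machines in a fixed way, and run $\mathcal A$. \emph{Accept} if the output has density more than $2\sqrt\Delta$. The test takes $O(r)$ rounds. (We relabel by sorting random $O(\log n)$-bit keys, which are distinct with high probability.) The acceptance probability depends only on the isomorphism type of the graph. Call it $p_i$ for $Z_i$.

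In $Z_0$, the pair $(V(X),V(X))$ has density $\Delta$, and $\Delta/\alpha>2\sqrt\Delta$. So $p_0\ge2/3$. For $Z_q$, root the forest. For any $S,T$, at most $\min\{|S|,\Delta|T|\}\le\sqrt{\Delta|S||T|}$ edges go from a child in $S$ to its parent in $T$. The symmetric bound holds for edges from a parent to a child. Every pair thus has density at most $2\sqrt\Delta$, and $p_q=0$.

\paragraph{Multiplying permutations.}
Given $\pi_1,\dots,\pi_\ell$, each graph $F_i(a,b)$ can be built in $O(1)$ rounds, since each edge depends on at most one value $\pi_j(x)$. Let $f(a,b)$ be the sum of the acceptance probabilities of $F_i(a,b)$ over $0\le i<q$. By Lemma~\ref{lem:hybrid},
\[
f(a,b)=\begin{cases}p_0+\dots+p_{q-1}&\text{if }\pi(a)=b,\\ p_1+\dots+p_q&\text{otherwise.}\end{cases}
\]
The first value exceeds the second by at least $2/3$. We run $O(q^2\log n)$ independent tests in parallel for every triple $(i,a,b)$. By Hoeffding's inequality, this estimates every $f(a,b)$ within $1/4$ with high probability. Then $\pi(a)$ is the $b$ with the largest estimate. So we can multiply $\ell$ permutations in $O(r)$ rounds with polynomially many machines.

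\paragraph{Solving the cycle problem.}
Number the $2n$ ordered pairs of adjacent vertices of the cycle instance by sorting. Let $\phi$ map $(u,v)$ to $(v,w)$, where $w\ne u$ is the other neighbor of $v$. The permutation $\phi^{n/2}$ is the identity exactly when the input has two cycles.

Write $n/2$ in base $\ell$. Since $\phi^{\ell i+j}=(\phi^i)^\ell\phi^j$, we can compute $\phi^{n/2}$ with $O(\log n/\log\ell)$ products of at most $\ell$ permutations each. This takes $O(r\log n/\log\ell)=o(\log n)$ rounds with $O(n^{\delta'})$ memory per machine, contradicting Conjecture~\ref{conj}.
\end{proof}

\emph{Remark.} For undirected DS, $X$ has density $\Delta/2$ and every forest has density below $1$. The same proof applies if the test accepts outputs of density at least $1$.

\section{Conclusion and future work}
For fixed $\eps$ and every $\alpha\in[1+\eps,n]$, an $\alpha$-approximate directed DS can be computed in $O(\log(1+\log_\alpha n))$ sublinear MPC rounds with near-linear total memory. The one-versus-two cycles conjecture rules out asymptotically fewer rounds. The upper bound is unconditional, but its optimality rests on that conjecture.

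Three questions remain. First, we treat $\eps$ as a constant; what is the right dependence on $\eps$ as it tends to $0$? Second, can the same bounds be achieved deterministically? Third, can the total memory be reduced to exactly $O(m+n)$ on sparse graphs?

\end{document}
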